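\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry,amssymb,amsthm,enumitem,hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\adj}{adj}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title[Reversals and the XXZ ferromagnet]{The weighted interchange process with reversals on $\ZZ^d$: symmetry breaking in the XXZ ferromagnet}
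\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The interchange process with reversals, weighted by a factor $2$ per loop, represents the spin-$\tfrac12$ \textsc{xxz}-model. We prove that it has infinite loops when the proportion of reversals is small. As a consequence, the easy-plane quantum Heisenberg ferromagnet with anisotropy close to the isotropic value is spontaneously magnetised, at low temperature in every dimension $d\geq3$ and in the ground state for $d=2$. This regime lies outside the range of reflection positivity, and its ground states are not known explicitly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Loop representations turn questions about magnetic order into questions about the size of random loops. T\'oth \cite{T} built such loops from transpositions to describe the quantum Heisenberg ferromagnet. Aizenman and Nachtergaele \cite{AN} built them from reversals to describe the antiferromagnet. Ueltschi \cite{U} showed that a mixture, with a proportion $\nu$ of transpositions, describes the \textsc{xxz}-model.

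Bj\"ornberg, Kotowski, Lees and Mi\l o\'s \cite{BKLM} determined the law of the large loops of this mixture on the complete graph, without a loop weight. The spin system that motivates their work lives on $\ZZ^d$ and gives each loop weight $2$. There the first question is whether large loops occur at all.

For $\nu\leq\frac12$ and $d\geq3$ they do, by reflection positivity \cite{DLS,KLS,KK,U}. The isotropic ferromagnet $\nu=1$ was recently shown to order in \cite{OAI1}. The range $\frac12<\nu<1$ is the easy-plane ferromagnet. It has neither the reflection positivity of the first case nor the product ground states of the second. To our knowledge, order has not been proved for any $\nu$ in this range at spin $\frac12$. In this paper we prove it for all $\nu$ close to $1$.

\subsection{Definitions}

Fix $d\geq2$, $\nu\in[0,1]$ and $\beta>0$. Let $V=\{0,\dots,L-1\}^d$ with nearest-neighbour edges, and let $S_\beta$ be a circle of circumference $\beta$, which we picture as vertical and call time. Under the measure $\rho$, each edge carries two Poisson processes on $S_\beta$: \emph{crosses} with intensity $\nu$ and \emph{bars} with intensity $1-\nu$. All these processes are independent.

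A configuration $\omega$ divides $V\times S_\beta$ into \emph{loops}. To trace a loop, move vertically and jump across each cross or bar that you meet. Keep the vertical direction at a cross and reverse it at a bar. The length $|\gamma|$ of a loop is its total vertical length. For $h\geq0$ set
\begin{equation}\label{eq:Xi}
\Xi(h)=\int\prod_{\gamma}2\cosh\big(\tfrac12h|\gamma|\big)\,d\rho(\omega).
\end{equation}
By \cite{T,AN,U}, after relabelling the spin axes, $\Xi(h)=\Tr e^{-\beta H}$ for the spin-$\frac12$ Hamiltonian
\[
H=-2\sum_{\{x,y\}}\Big(S^1_xS^1_y+S^2_xS^2_y+\Delta S^3_xS^3_y-\tfrac14\Big)-h\sum_xS^1_x,
\qquad \Delta=2\nu-1.
\]
At $h=0$ it is invariant under rotations about the third axis. The \emph{pressure} and the \emph{spontaneous magnetisation} are
\[
p(\beta,h)=\lim_{L\to\infty}\frac{\log\Xi(h)}{\beta L^d},\qquad
m^*(\beta,\nu)=\lim_{h\dn0}\frac{p(\beta,h)-p(\beta,0)}{h}\in[0,\tfrac12].
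\]
The pressure is convex in $h$, and is unchanged if $V$ is replaced by a torus.

We also allow $\beta=\infty$. If $E_0$ is the lowest eigenvalue of $H$, then $0\leq\log\Xi(h)+\beta E_0\leq L^d\log2$. Hence $(\beta L^d)^{-1}\log\Xi(h)$ has a limit $p(\infty,h)$ as $\beta,L\to\infty$ in any manner, equal to minus the ground state energy per site. We define $m^*(\infty,\nu)$ from it as above.

\subsection{Main result}

\begin{thm}\label{thm:main}
For each $d\geq2$ there are constants $C,c>0$ such that the following holds for all $\nu\in[\frac12,1]$.
\begin{enumerate}[leftmargin=*]
\item If $d\geq3$ and $1\leq\beta\leq\infty$, then
\[
m^*(\beta,\nu)\geq\tfrac12-C\big((1-\nu)^c+\beta^{-c}\big).
\]
\item If $d=2$, then $m^*(\infty,\nu)\geq\tfrac12-C(1-\nu)^c$.
\end{enumerate}
\end{thm}

Thus there is $\Delta_0<1$ such that for every $\Delta\in(\Delta_0,1)$ the rotation symmetry is broken. The temperature at which this is guaranteed in $d\geq3$ is uniform in $\Delta$. In $d=2$ the restriction to ground states is necessary, by the Mermin--Wagner theorem \cite{MW}. In the language of hard-core bosons, the theorem gives Bose--Einstein condensation in the quasi-average sense, at half filling and with nearest-neighbour attraction.

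To state the result in terms of loops, let $\PP^h_L$ be the probability measure on the torus of side $L$ with density proportional to the integrand in \eqref{eq:Xi}. Let $\gamma_0$ be the loop through a fixed point.

\begin{corollary}\label{cor:loops}
Let $d\geq3$, $\nu\in[\frac12,1]$ and $1\leq\beta<\infty$. For every $h>0$,
\[
\liminf_{L\to\infty}\PP^h_L\big(|\gamma_0|\geq1/h\big)\geq1-4C\big((1-\nu)^c+\beta^{-c}\big).
\]
\end{corollary}

So when $\nu$ is close to $1$ and $\beta$ is large, the loop through a given point is infinite with high probability in the limit $L\to\infty$, $h\dn0$.

Even rare bars change the problem. When $\nu=1$ every loop moves upwards, and a loop can only close by winding around $S_\beta$. Once bars are present, finite loops persist at $\beta=\infty$, and a long loop spends about half of its length moving in each direction. The same effect is responsible for the change from PD(1) to PD($\frac12$) in \cite{BKLM}.

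We do not reach the whole interval $\frac12<\nu<1$. Nor do we prove long-range order on the torus at $h=0$, or a Poisson--Dirichlet law. The loop weight $2$ is essential in Proposition~\ref{prop:bernoulli}, so the unweighted process is not covered.

\subsection{Outline and related works}

We cut the loops at a set of points called \emph{pins}, and aim to show that a path leaving a sparse set of pins is unlikely to come back to it. There are three ingredients.

The first two are exact, hold for every $\nu$, and are proved in Section~\ref{sec:pins}. The number of returning paths has the exponential moments of a sum of independent Bernoulli variables, so it suffices to bound its mean. Moreover, if the paths are oriented at random, this mean is a hitting probability for a Markov chain in a random environment. This holds in spite of the reversals.

The chain is confined to strands which have its current direction, and these have density about $\frac12$. The third ingredient, in Section~\ref{sec:cells}, is that stirring connects such strands, outside small clusters of bad cells. In Section~\ref{sec:returns} we turn this into an energy estimate for the chain. The bound on bad cells uses the return estimate for strictly larger sets of pins, so the argument closes by induction.

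The closest earlier work is \cite{OAI1}, which treats $\nu=1$ for all spins; see also \cite{OAI2}. The general plan of pinning, using stable polynomials, and arguing by induction on the pins is, to the best of our recollection, the plan of that paper, and we claim no credit for it. We use none of its results. Stable polynomials were brought to the exclusion process by Borcea, Br\"and\'en and Liggett \cite{BBL}. Proposition~\ref{prop:walk} is a form of the classical relation between Euler tours and spanning trees \cite{AB}. The construction in Appendix~\ref{app:trees} follows R\'ath \cite{R}.

For $\Delta>1$, order at low temperature was proved by Kennedy \cite{K} with a Peierls argument. Speer \cite{Sp} showed that reflection positivity fails for the ferromagnet. The classical easy-plane model close to the isotropic point is studied in \cite{GM}. For the unweighted process without reversals, Schramm \cite{S} treated the complete graph, and Elboim and Sly \cite{ES} found infinite cycles on $\ZZ^d$ for $d\geq5$. Klippel \cite{Kl} obtains macroscopic loops on sparse random graphs.

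\section*{Notation}
\begin{center}
\begin{tabular}{ll}
$P$, $\PP_P$ & a set of pins, and the pinned loop measure\\
$X_T$ & number of paths with both ends at pins of $T$\\
$K$, $G$, $\cD$ & the Markov chain, its Green function and its Dirichlet form\\
$r$, $\tau$ & width and height of a cell\\
$Q_z$, $Q_z^a$ & a box of side $r$, and its enlargement by $a$ boxes\\
$\Gamma$, $D$ & the graph of cells, and the dimension of its components\\
$Z$, $T(Z)$ & an admissible set of cells, and the pins attached to it\\
$C,c$ & positive constants depending only on $d$\\
$|\cdot|$ & the $\ell^\infty$-norm, or cardinality
\end{tabular}
\end{center}

\section{Pins}\label{sec:pins}

From now on we generate the crosses from \emph{switches}. These form a Poisson process of intensity $2\nu$ on each edge, and each is independently on or off with probability $\frac12$. A switch which is on is a cross, and a switch which is off has no effect. The switches are regarded as part of $\omega$.

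Let $P\subset V\times S_\beta$ be a finite set, whose points we call \emph{pins}. Cutting at a pin creates two \emph{legs}, an upper and a lower one. The loops which meet $P$ break into $|P|$ \emph{paths}, each joining two legs. The remaining loops are called \emph{closed}, and $c_P(\omega)$ is their number. Let $\PP_P$ be the probability measure proportional to $2^{c_P}d\rho$. For $T\subseteq P$, let $X_T$ be the number of paths with both ends at pins of $T$.

\begin{lemma}\label{lem:basic}\hspace{1cm}
\begin{enumerate}[leftmargin=*]
\item Under $\PP_P$, the switches and bars are stochastically dominated by independent Poisson processes of intensities $4\nu$ and $2(1-\nu)$.
\item For finite $T$ and $F\geq0$ we have $\EE_P[F]\leq\EE_{P\cup T}[2^{X_T}F]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Adding a switch or a bar changes $c_P$ by at most $1$. The conditional (Papangelou) intensity of $\PP_P$ is therefore at most twice that of $\rho$, and this implies domination \cite{GK}.

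For (2), the density of $\PP_P$ with respect to $\PP_{P\cup T}$ is $2^N/\EE_{P\cup T}[2^N]$, where $N$ is the number of loops which meet $T$ but not $P$. Each such loop contains a path counted by $X_T$, so $0\leq N\leq X_T$.
\end{proof}

\subsection{The number of returns}

\begin{proposition}\label{prop:bernoulli}
For $T\subseteq P$ and $a\geq1$,
\[
\EE_P[a^{X_T}]\leq\exp\big((a-1)\EE_P[X_T]\big).
\]
\end{proposition}

\begin{proof}
We discretise time. At each of $N$ equally spaced times, chosen to avoid the pins, place one \emph{gate} on each edge, in a fixed order. A gate is a cross with probability $\nu\beta/N$, a bar with probability $(1-\nu)\beta/N$, and has no effect otherwise. Weight the configurations by $2^{c_P}$. Since $c_P$ is at most $L^d$ plus the number of crosses and bars, the weights are uniformly integrable. So the law of $X_T$ converges as $N\to\infty$, and it suffices to treat the discrete model for large $N$.

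A polynomial is \emph{stable} if it does not vanish when all variables lie in the open upper half-plane. Products of stable polynomials are stable. Identifying variables, setting a variable equal to a real number, and applying $\partial_z+\partial_{z'}$ each give a stable polynomial or zero \cite[Lemma 2.4]{W}.

Attach a variable to each of the four half-lines at each gate. A gate pairs its half-lines in one of three ways, with probabilities $w_1,w_2,w_3$. We associate with it the form
\[
w_1(z_1+z_2)(z_3+z_4)+w_2(z_1+z_3)(z_2+z_4)+w_3(z_1+z_4)(z_2+z_3).
\]
This equals $y_0^2-w_1y_1^2-w_2y_2^2-w_3y_3^2$ in the coordinates
\[
y_0=\tfrac12(z_1+z_2+z_3+z_4),\qquad y_1=\tfrac12(z_1+z_2-z_3-z_4),
\]
with $y_2,y_3$ defined similarly. A quadratic form with nonnegative coefficients and exactly one positive eigenvalue is stable \cite[Theorem 5.3]{COSW}.

Multiply the forms of all gates. Whenever two half-lines with variables $z,z'$ make up a vertical interval without a pin, apply $\partial_z+\partial_{z'}$ and then set $z=z'=0$. This maps $(z+z_1)(z'+z_2)$ to $z_1+z_2$, and it maps $z+z'$ to $2$. So it joins strands and gives each closed loop weight $2$. The remaining variables correspond to the legs, and we conclude that
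\[
\EE_P\Big[\prod_{\text{paths }\{e,e'\}}(z_e+z_{e'})\Big]
\]
is stable.

Now set $z_e=\zeta$ on the $2|T|$ legs of $T$, and $z_e=1$ on the others. There are $X_T$ paths with two ends in $T$, $2|T|-2X_T$ with one, and $|P|-2|T|+X_T$ with none. We obtain a positive multiple of
\[
(1+\zeta)^{2|T|}\,\EE_P\Big[\Big(\frac{4\zeta}{(1+\zeta)^2}\Big)^{X_T}\Big].
\]
This is a real stable polynomial in one variable, so its zeros are real. Every non-real $t$ equals $4\zeta/(1+\zeta)^2$ for some non-real $\zeta$. Hence $\EE_P[t^{X_T}]$ has only real zeros, and they cannot be positive. It follows that $\EE_P[t^{X_T}]=\prod_i(1+p_i(t-1))$ with $p_i\in[0,1]$ and $\sum_ip_i=\EE_P[X_T]$, which gives the claim.
\end{proof}

\subsection{A random walk representation}

Given $\omega$, orient the paths independently and uniformly. We keep the notation $\PP_P$ for the joint law.

Cut each circle $\{x\}\times S_\beta$ at the pins, at the switches and bars incident to $x$, and at a finite set of deterministic times to be chosen later. The resulting intervals are \emph{segments}. A segment is \emph{open} if it lies on a path, and it then has a direction $\up$ or $\dn$. An open segment is \emph{first} if it leaves a pin, and \emph{last} if it enters one.

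The \emph{environment} $\cE$ consists of the positions of all switches and bars, the closed loops, and the directions of the open segments. A switch is \emph{active} if both strands through it are open and have the same direction. At every other switch, $\cE$ determines how the open segments are joined.

Define a matrix $K$ indexed by the open segments. Put $K(e,e')=\frac12$ if $e$ enters and $e'$ leaves the same active switch. Put $K(e,e')=1$ if $e$ ends neither at an active switch nor at a pin, and $e'$ is its successor. All other entries are $0$. The rows of $K$ sum to $1$, except that those of last segments vanish. The columns sum to $1$, except that those of first segments vanish.

\begin{proposition}\label{prop:walk}
The matrix $G=(I-K)^{-1}$ exists. If $e$ is a first segment and $e'$ a last segment, then
\[
\PP_P(\text{the path starting with $e$ ends with $e'$}\mid\cE)=G(e,e').
\]
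\end{proposition}

\begin{proof}
The configurations compatible with $\cE$ are obtained by setting the active switches in any way that creates no cycle of open segments. They all have the same closed loops and $|P|$ paths, so they are equally likely.

Set the active switches independently and uniformly, without this constraint. Let $\pi$ be the resulting successor matrix, so that $\EE\pi=K$. Flipping one switch changes $\pi$ by a fixed matrix of rank one. Hence every minor of $I-\pi$ is affine in the state of each switch, and by independence
\[
\EE\det(I-\pi)=\det(I-K),\qquad\EE\adj(I-\pi)=\adj(I-K).
\]
If there is no cycle, then $\pi$ is nilpotent. In that case $\det(I-\pi)=1$, and $\adj(I-\pi)(e,e')$ is the indicator that $e$ leads to $e'$.

If there is a cycle, the corresponding rows of $I-\pi$ sum to zero. The cycle contains neither $e$ nor $e'$, so both the determinant and this entry of the adjugate vanish.

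Thus $\det(I-K)>0$ is the probability of having no cycle, and the conditional probability in question is $\adj(I-K)(e,e')/\det(I-K)$.
\end{proof}

The chain is not reversible, but it can be controlled by its symmetric part. For a real function $\ph$ on the open segments let
\begin{equation}\label{eq:dirichlet}
\cD(\ph)=\langle\ph,(I-K)\ph\rangle
=\tfrac12\sum_{e,e'}K(e,e')\big(\ph(e)-\ph(e')\big)^2+\tfrac12\sum_{e\text{ first}}\ph(e)^2+\tfrac12\sum_{e\text{ last}}\ph(e)^2 .
\end{equation}
This form is positive definite, because every open segment leads to a pin. Put $\|f\|_*=\sup_{\ph\neq0}\langle f,\ph\rangle/\cD(\ph)^{1/2}$. Then
\begin{equation}\label{eq:dual}
\langle f,G\tilde f\rangle\leq\|f\|_*\|\tilde f\|_* .
\end{equation}
Indeed, $\ph=G\tilde f$ satisfies $\cD(\ph)=\langle\ph,\tilde f\rangle\leq\|\tilde f\|_*\cD(\ph)^{1/2}$, so $\cD(\ph)^{1/2}\leq\|\tilde f\|_*$.

\section{Good cells}\label{sec:cells}

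In this section we divide space-time into cells. We show that a bound on returns for larger sets of pins makes bad cells rare. The precise statement is Proposition~\ref{prop:bad}.

\subsection{Definitions}

We treat two cases together. In \emph{Case A} we have $d\geq3$ and put $D=d$. In \emph{Case B} we have $d=2$ and put $D=3$. Let $r$ be an integer, large in terms of $d$ only, and set
\[
J=84(d+1)^2,\qquad n=r^{3d+3},\qquad q=n^{-4(d+1)}=r^{-J/7},\qquad k=\lceil r^{2/3}\rceil.
\]
We assume throughout that $L=r\ell$ and
\begin{equation}\label{eq:assume}
1-\nu\leq r^{-J-d-1},\qquad\beta=M\tau,\qquad\sqrt r\leq\tau\leq2\sqrt r,\qquad M\geq10n,
\end{equation}
for integers $\ell$ and $M$. In Case B we take $M=\ell$. Segments are cut at the times $j\tau$, and \emph{layer} $j$ is the time interval $[j\tau,(j+1)\tau]$.

For $z\in\ZZ^d$ let $Q_z=rz+\{0,\dots,r-1\}^d$, and let $Q^a_z$ be the union of the $Q_{z'}$ with $|z'-z|\leq a$. A \emph{cell} is a pair $y=(z,j)$, and its \emph{tile} is $Q_z\times\{j\tau\}$.

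The cells are the vertices of a graph $\Gamma$. In Case A we take $j\in\ZZ/M\ZZ$ and join $(z,j)$ to $(z',j)$ when $z,z'$ are nearest neighbours. In Case B we take $\Gamma=\ZZ^2\times\ZZ$ with its nearest-neighbour edges. In both cases each component of $\Gamma$ is a copy of $\ZZ^D$, with $D\geq3$.

A cell is \emph{interior} if $z\in[4n,\ell-4n)^d$ and, in Case B, also $j\in[4n,M-4n)$. Let $P_0$ be the union of the tiles of the non-interior cells with $z\in[0,\ell)^d$ and $0\leq j<M$. From now on a \emph{pin set} is the union of $P_0$ with the tiles of some interior cells. A cell is \emph{grounded} if it is not interior or if its tile is contained in $P$.

A \emph{chain} is a sequence of switches at increasing times, whose edges are crossed in this order by some nearest-neighbour walk. The cell $(z,j)$ is \emph{quiet} if, during layer $j$, the edges with an endpoint in $Q^5_z$ carry no bar, at most $r^{d+1}$ switches, and no chain of length $k$.

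Failing to be quiet is an increasing event. Under the dominating processes of Lemma~\ref{lem:basic}, its probability is at most
\begin{equation}\label{eq:quiet}
Cr^{d+1}(1-\nu)+e^{-r}+Cr^d\frac{(8d\tau)^k}{k!}\leq Cr^{-J}.
\end{equation}

A \emph{line} in layer $j$ is the piece of loop obtained by moving upwards from a point $(x,j\tau)$ to the top of the layer. If $(z,j)$ is quiet, the lines starting in $Q^4_z$ meet no bar and move a distance less than $k$. Each of them is either closed, or open with a constant direction. Two lines \emph{meet} when they pass through the same switch, whether it is on or off. A family of lines is \emph{connected} in a region if any two of its members are joined by a sequence of meetings in that region between members.

\begin{definition}\label{def:good}
An interior cell $(z,j)$ is \emph{good} if $(z,j)$ and $(z,j-1)$ are quiet and the following hold in layer $j$.
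\begin{enumerate}[leftmargin=*,label=(G\arabic*)]
\item At most $J$ lines starting in $Q^3_z$ are closed.
\item For each direction and each $Q_{z'}\subseteq Q^1_z$, some open line with that direction starts in $Q_{z'}$, at distance more than $k$ from its complement.
\item For each direction, the open lines with that direction which start in $Q_z^1$ belong to a single family of open lines with that direction that is connected in $Q^2_z$.
\end{enumerate}
A cell is \emph{bad} if it is neither good nor grounded.
\end{definition}

A nonempty set $Z$ of interior cells, contained in one component of $\Gamma$, is \emph{admissible} if
\begin{equation}\label{eq:admissible}
\sum_{y'\in Z\setminus\{y\}}\frac1{|y-y'|}\leq\frac1{10n}\qquad\text{for all }y\in Z.
\end{equation}
In particular, its cells are at least $10n$ apart. Let $T(Z)=\bigcup_{(z,j)\in Z}Q^5_z\times\{j\tau\}$. The statement to be proved by induction is
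\[
\mathrm{R}(P):\qquad\EE_P[X_{T(Z)}]\leq|Z|/r\quad\text{for every admissible $Z$ with }T(Z)\subseteq P.
\]

\begin{proposition}\label{prop:bad}
Suppose that $\mathrm R(P')$ holds for every pin set $P'\supsetneq P$. Then for every admissible $Z$,
\[
\PP_P(\text{all cells of $Z$ are bad})\leq q^{|Z|}.
\]
\end{proposition}

\subsection{Comparison with free stirring}

Consider a Poisson process of switches of intensity $2\nu$ on the edges inside $Q^3_z$, during one layer, with no bars and no weight. Give the lines independent uniform labels $\xi_x\in\{\up,\dn\}$, indexed by their starting points. A \emph{relabelling} is a map $Q^3_z\to\{\up,\dn,\circ\}$ which differs from $\xi$ in at most $J$ points. Let $\cF$ be the event that (G2) and (G3) hold for every relabelling, where `open with a given direction' now means having that label.

\begin{proposition}\label{prop:free}
The probability that $\cF$ fails is at most $r^{-J}$.
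\end{proposition}

The proof is given in Appendix~\ref{app:free}.

\begin{proof}[Proof of Proposition~\ref{prop:bad}]
We may assume that no cell of $Z$ is grounded. Put $T=T(Z)$ and $P'=P\cup T$, so that $P'\supsetneq P$. Write $X=X_T$ for the number of returns when the pins are $P'$. By $\mathrm R(P')$ and Proposition~\ref{prop:bernoulli},
\begin{equation}\label{eq:expX}
\EE_{P'}[a^X]\leq e^{(a-1)|Z|/r},\qquad a\geq1.
\end{equation}

We construct the orientation of the paths of $P$ as follows. Let $(\xi_x)_{x\in T}$ be independent uniform directions, independent of $\omega$. If a path contains the segment just above exactly one point $x\in T$, orient it so that this segment has direction $\xi_x$. Orient all other paths using further independent coins. This gives the correct law.

Call $x\in T$ \emph{exceptional} if one of its legs belongs to a path counted by $X$. There are at most $2X$ exceptional points. If $x$ is not exceptional, both paths of $P'$ at $x$ end in $P\setminus T$. The segment above $x$ is then open for $P$ and has direction $\xi_x$.

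For $y=(z,j)\in Z$, let $\cF_y$ be the event $\cF$ for the labels $\xi$ and the switches inside $Q^3_z$ in layer $j$. If $y$ is quiet, the lines which visit $Q^2_z$ are the same in this restricted process as in $\omega$. Hence $y$ is good provided that $(z,j)$ and $(z,j-1)$ are quiet, that $Q^5_z\times\{j\tau\}$ contains at most $J$ exceptional points, and that $\cF_y$ occurs. So if all cells of $Z$ are bad, one of the following holds:
\begin{enumerate}[leftmargin=*,label=(\roman*)]
\item the quietness condition fails for at least $|Z|/3$ of them;
\item $X\geq J|Z|/6$;
\item at least $|Z|/3$ of them are quiet and violate $\cF_y$.
\end{enumerate}

The regions belonging to different cells of $Z$ are disjoint. By Lemma~\ref{lem:basic}(1) and \eqref{eq:quiet}, the probability of (i) is at most $(Cr^{-J/3})^{|Z|}$.

By Lemma~\ref{lem:basic}(2) and \eqref{eq:expX}, the probability of (ii) is at most
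\[
r^{-J|Z|/6}\,\EE_{P'}[(2r)^X]\leq(e^2r^{-J/6})^{|Z|}.
\]

For (iii), fix $Z'\subseteq Z$. Let $\omega_1$ be the part of $\omega$ on the edges inside $Q^3_z$ during layer $j$, for $(z,j)\in Z'$, and let $\omega_0$ be the rest. Let $\mathcal B$ be the event that $\omega_1$ contains no bar and that all cells of $Z'$ are quiet for the configuration $\omega_0$.

On $\mathcal B$, follow a loop downwards from a point of $Q_z^3$ in layer $j$. It meets no bar, and it cannot leave $Q^5_z$, since that would require a chain of length $k$ in $\omega_0$. It therefore reaches a pin of $T$. So no closed loop of $P'$ visits $Q^3_z$ in this layer, either in $\omega$ or in $\omega_0$, and $c_{P'}(\omega)=c_{P'}(\omega_0)$.

It follows that under $\PP_{P'}(\,\cdot\mid\mathcal B)$ the switches of $\omega_1$ form a Poisson process of intensity $2\nu$. If all cells of $Z'$ are quiet then $\mathcal B$ occurs. By Proposition~\ref{prop:free}, the $\PP_{P'}$-probability that they are all quiet and all violate $\cF_y$ is at most $r^{-J|Z'|}$.

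Summing over $Z'$ and using Lemma~\ref{lem:basic}(2), Cauchy--Schwarz and \eqref{eq:expX}, we bound the probability of (iii) by
\[
\EE_{P'}[4^X]^{1/2}\big(2^{|Z|}r^{-J|Z|/3}\big)^{1/2}\leq(Cr^{-J/6})^{|Z|}.
\]
For large $r$ the three bounds add up to at most $r^{-J|Z|/7}$.
\end{proof}

\subsection{Clusters of bad cells}

Two cells in the same component of $\Gamma$ are \emph{$*$-adjacent} if they are at distance $1$. A \emph{cluster} is a $*$-connected component of the set of bad cells. Clusters are finite, since bad cells are interior. The \emph{filling} of a cluster $\cC$ is its union with the finite nearest-neighbour components of $\ZZ^D\setminus\cC$. A cell is \emph{enclosed} if it lies in the filling of some cluster.

Put $w(y)=(1+\diam\cC)^{2D}$ if $y$ belongs to the cluster $\cC$, and $w(y)=1$ if $y$ is not bad.

\begin{corollary}\label{cor:clusters}
Under the assumption of Proposition~\ref{prop:bad}, every cell $y$ satisfies
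\[
\EE_P[w(y)]\leq C,\qquad\PP_P(y\text{ is enclosed})\leq Cn^{-3d-2}.
\]
\end{corollary}

This is a standard consequence of Proposition~\ref{prop:bad}, and is proved in Appendix~\ref{app:trees}.

\section{Returns}\label{sec:returns}

The goal of this section is the following result, from which Theorem~\ref{thm:main} follows quickly.

\begin{proposition}\label{prop:returns}
If $r$ is large enough and \eqref{eq:assume} holds, then $\mathrm R(P)$ holds for every pin set $P$.
\end{proposition}

We start with two deterministic lemmas, which bound $\|\cdot\|_*$ by an energy on $\Gamma$.

\subsection{From segments to cells}

Fix a direction and a function $\ph$ on the open segments. A \emph{bottom segment} of the cell $(z,j)$ is an open segment with that direction, lying in layer $j$, whose lower endpoint belongs to the tile of the cell.

We define $\psi$ on the cells which are not bad. If $y$ is grounded, put $\psi(y)=0$. Otherwise $y$ is good, and we put $\psi(y)=\ph(e_y)$ for a fixed bottom segment $e_y$ of $y$, which exists by (G2).

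Let $\cD_y$ be the sum of those terms in \eqref{eq:dirichlet} which involve a segment over $Q^5_z$ in layer $j-1$ or $j$. Then $\sum_y\cD_y\leq C\cD(\ph)$.

\begin{lemma}\label{lem:cells}
Let $y,y'$ be cells which are not bad. If $e$ is a bottom segment of $y$, then $|\ph(e)-\psi(y)|^2\leq Cr^{d+1}\cD_y$. If $y$ and $y'$ are neighbours in $\Gamma$, then
\[
|\psi(y)-\psi(y')|^2\leq Cr^{d+1}(\cD_y+\cD_{y'}).
\]
\end{lemma}

\begin{proof}
A bottom segment of a grounded cell is first or last, so the first claim holds for grounded $y$.

Let $y=(z,j)$ be good and not grounded. Consecutive segments of an open line are joined by an entry of $K$ of size at least $\frac12$. When two open lines with the same direction meet, the switch is active, so all four segments at it are joined by such entries. By quietness there are at most $Cr^{d+1}$ segments over $Q^5_z$ in layers $j-1$ and $j$. Now (G3) and Cauchy--Schwarz give
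\begin{equation}\label{eq:hub}
|\ph(e)-\psi(y)|^2\leq Cr^{d+1}\cD_y
\end{equation}
for every segment $e$ of an open line, with the given direction, which starts in $Q^1_z$. This proves the first claim.

For the second claim we may assume that $y$ is not grounded. If $y'=(z',j)$, then (G2) provides a bottom segment of $y'$ to which both \eqref{eq:hub} and the first claim for $y'$ apply.

It remains to treat $y'=(z,j\pm1)$, which occurs only in Case B. Take the line given by (G2) which starts in $Q_z$ at distance more than $k$ from its complement. It ends in the tile of $(z,j+1)$. There it either ends at a pin, if that cell is grounded, or continues with a bottom segment of that cell. This handles $y'=(z,j+1)$.

If $y'=(z,j-1)$ is not grounded, exchange the roles of $y$ and $y'$. If it is grounded, follow the same line downwards through layer $j-1$. As $(z,j-1)$ is quiet, we reach a pin in the tile of $y'$ after at most $Cr^{d+1}$ segments. Cauchy--Schwarz again gives the bound.
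\end{proof}

Let $g$ be the Green function of the graph Laplacian on $\ZZ^D$. We use the standard bounds \cite{LL}
\begin{equation}\label{eq:green}
0<g(y)\leq C(1+|y|)^{2-D},\qquad|\nabla g|(y)\leq C(1+|y|)^{1-D}.
\end{equation}
Here $|\nabla u|(y)$ is the largest increment of $u$ along an edge at $y$. Convolution with $g$ acts on each component of $\Gamma$ separately.

\begin{lemma}\label{lem:energy}
Let $f\geq0$ be supported on bottom segments, with a fixed direction, of cells which are not enclosed. Let $\sigma(y)$ be the sum of $f$ over the bottom segments of $y$. Then
\[
\|f\|_*^2\leq Cr^{d+1}\sum_y\Big(\sigma(y)^2+w(y)\,|\nabla(g*\sigma)|(y)^2\Big).
\]
\end{lemma}

\begin{proof}
Let $\ph$ and $\psi$ be as above. By Lemma~\ref{lem:cells} and Cauchy--Schwarz,
\[
\Big|\langle f,\ph\rangle-\sum_y\sigma(y)\psi(y)\Big|^2\leq Cr^{d+1}\cD(\ph)\sum_y\sigma(y)^2 .
\]

For a cluster $\cC$, let $\partial\cC$ be the set of cells outside its filling which are $*$-adjacent to $\cC$. This set contains no bad cell, and it is nearest-neighbour connected by \cite[Lemma 2.1]{DP} or \cite{Ti}. Two fillings are disjoint or nested, and if the filling of $\cC$ is maximal then no cell of $\partial\cC$ is enclosed.

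Define $\tilde\psi=\psi$ on the cells which are not enclosed. On each maximal filling, let $\tilde\psi$ be constant and equal to $\psi$ at some cell of $\partial\cC$. Then $\tilde\psi$ has finite support. With $u=g*\sigma$, summation by parts gives
\[
\sum_y\sigma(y)\psi(y)=\sum_y\sigma(y)\tilde\psi(y)=\sum_{\{y,y'\}}\big(u(y)-u(y')\big)\big(\tilde\psi(y)-\tilde\psi(y')\big).
\]

Edges inside a filling contribute nothing. On edges between cells which are not enclosed, $\tilde\psi$ agrees with $\psi$. Every other edge joins a cluster $\cC$ to $\partial\cC$. Along such an edge, the increment of $\tilde\psi$ is at most $(|\partial\cC|\,I_\cC)^{1/2}$, where $I_\cC$ is the sum of the squared increments of $\psi$ over the edges within $\partial\cC$. The total contribution of these edges, for a given $\cC$, is at most
\[
C\Big(|\cC|\,|\partial\cC|\sum_{y\in\cC}|\nabla u|(y)^2\Big)^{1/2}I_\cC^{1/2}
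\leq C\Big(\sum_{y\in\cC}w(y)|\nabla u|(y)^2\Big)^{1/2}I_\cC^{1/2}.
\]
Each edge lies in at most $3^D$ of the sets $\partial\cC$. Cauchy--Schwarz and Lemma~\ref{lem:cells} now give
\[
\Big|\sum_y\sigma(y)\psi(y)\Big|^2\leq Cr^{d+1}\cD(\ph)\sum_yw(y)|\nabla u|(y)^2.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition~\ref{prop:returns}}

There are finitely many pin sets, so we may use downward induction. Assume $\mathrm R(P')$ for all $P'\supsetneq P$, an empty assumption if $P$ is maximal. Then Corollary~\ref{cor:clusters} applies to $P$. Let $Z$ be admissible with $T=T(Z)\subseteq P$. By Proposition~\ref{prop:walk},
\begin{equation}\label{eq:meanX}
\EE_P[X_T\mid\cE]=\sum_{e,e'}G(e,e'),
\end{equation}
where $e$ runs over the first segments and $e'$ over the last segments at pins of $T$. Each such segment is attached to one cell of $Z$, and each cell has at most $Cr^d$ of them.

\smallskip\noindent\emph{Irregular cells.}
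For $x=(z,j)\in Z$, let $N_x$ be the set of cells $(z',j')$ with $|z'-z|\leq3n$ and $|j'-j|\leq3n$. These sets are disjoint. Call $x$ \emph{regular} if every cell of $N_x$ is quiet and not enclosed. By \eqref{eq:quiet} and Corollary~\ref{cor:clusters},
\[
\PP_P(x\text{ is not regular})\leq Cn^{d+1}\big(r^{-J}+n^{-3d-2}\big)\leq C/n.
\]
By Proposition~\ref{prop:walk}, the sum in \eqref{eq:meanX} is at most $1$ when either $e$ or $e'$ is held fixed. So the terms in which $e$ or $e'$ is attached to an irregular cell have total expectation at most $Cr^d|Z|/n$.

\smallskip\noindent\emph{Spreading the endpoints.}
Let $e$ be a first segment attached to a regular cell $(z,j)$, and run the chain $K$ from $e$. For $n$ layers it meets no bar, so it moves monotonically in time unless it is killed at a pin. It travels a distance less than $k$ in each layer, because its jumps form a chain of switches.

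For $1\leq i\leq n$, let $\mu^i_e$ be the sub-probability distribution of the bottom segment that it visits in layer $j+i$, if it moves upwards, or in layer $j-i$, if it moves downwards. This is supported on cells within distance $2n$ of $(z,j)$. For a last segment $e'$, define $\tilde\mu^i_{e'}$ in the same way using the transposed matrix, which is also substochastic.

We claim that if $e$ and $e'$ are attached to regular cells, then
\begin{equation}\label{eq:spread}
G(e,e')=\langle\mu^i_e,G\tilde\mu^{i'}_{e'}\rangle,\qquad1\leq i,i'\leq n.
\end{equation}
Indeed, $G(e,e')$ is the total weight of the trajectories from $e$ to $e'$. Each of them begins with an initial part, ending at the segment that defines $\mu^i_e$. Likewise it ends with a final part, starting at the segment that defines $\tilde\mu^{i'}_{e'}$.

These two parts have no segment in common. If $e$ and $e'$ are attached to different cells, this is because the cells are far apart. If they are attached to the same cell, the initial part moves away from time $j\tau$ and the final part moves towards it. They therefore lie on different sides of that time or have different directions. Splitting each trajectory into its initial, middle and final parts gives \eqref{eq:spread}.

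Now put
\[
f=\sum_e\frac1n\sum_{i=1}^n\mu^i_e,\qquad\tilde f=\sum_{e'}\frac1n\sum_{i=1}^n\tilde\mu^i_{e'},
\]
with sums over the segments attached to regular cells. By \eqref{eq:spread} and \eqref{eq:dual}, the remaining part of \eqref{eq:meanX} equals
\[
\langle f,G\tilde f\rangle\leq\tfrac12\big(\|f\|_*^2+\|\tilde f\|_*^2\big).
\]

\smallskip\noindent\emph{The energy.}
We bound $\EE_P\|f\|^2_*$; the argument for $\tilde f$ is the same. By the triangle inequality we may treat the two directions separately, and so apply Lemma~\ref{lem:energy}.

Write $\sigma=\sum_x\sigma_x$, where $\sigma_x$ comes from the segments attached to the regular cell $x$. Then $\sigma_x$ is supported within distance $2n$ of $x$, on at most $2n$ layers, and has mass at most $Cr^d/n$ in each layer. By \eqref{eq:green},
\begin{equation}\label{eq:near}
\sum_y\Big(\sigma_x(y)^2+|\nabla(g*\sigma_x)|(y)^2\Big)\leq C\langle\sigma_x,g*\sigma_x\rangle
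\leq C\frac{r^{2d}}{n^2}\sum_{i,i'=-n}^n\frac1{1+|i-i'|}\leq C\frac{r^{2d}\log n}n .
\end{equation}

Outside $N_x$ we use the gradient bound in \eqref{eq:green} instead. This gives
\[
|\nabla(g*\sigma)|(y)\leq\sum_{x\text{ regular}}\mathbf 1_{N_x}(y)\,|\nabla(g*\sigma_x)|(y)+F(y)
\]
for a \emph{deterministic} function $F$. In Case B we may take
\[
F(y)=Cr^d\sum_{x\in Z}(n+|y-x|)^{1-D}.
\]
In Case A we take $1/n$ times the same expression, with the spatial distance, on each of the $2n$ layers concerned, and $F=0$ elsewhere.

For $D\geq3$ we have
\[
\sum_{y\in\ZZ^D}(n+|y-x|)^{1-D}(n+|y-x'|)^{1-D}\leq C(n+|x-x'|)^{2-D}.
\]
Together with \eqref{eq:admissible}, this gives $\sum_yF(y)^2\leq Cr^{2d}|Z|/n$ in both cases.

The sets $N_x$ are disjoint, and $w=1$ on $N_x$ when $x$ is regular. Combining Lemma~\ref{lem:energy} with \eqref{eq:near} and the bound $\EE_P[w(y)]\leq C$, we obtain
\[
\EE_P\|f\|_*^2\leq Cr^{3d+1}|Z|\,\frac{\log n}n .
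\]
Since $n=r^{3d+3}$, we conclude that
\[
\EE_P[X_T]\leq C|Z|\Big(\frac{r^d}n+\frac{r^{3d+1}\log n}n\Big)\leq\frac{|Z|}r
\]
for large $r$. The constants do not depend on $P$, so this proves $\mathrm R(P)$.\qed

\subsection{Proof of Theorem~\ref{thm:main}}

Assume \eqref{eq:assume} and take $P=P_0$. Let $W$ be the total length of the loops which meet $P_0$. In \eqref{eq:Xi}, bound the factor of a closed loop below by $2$, and that of any other loop by $e^{h|\gamma|/2}$. At most $|P_0|$ loops meet $P_0$, so Jensen's inequality gives
\begin{equation}\label{eq:jensen}
\Xi(h)\geq\int2^{c_{P_0}}e^{hW/2}\,d\rho\geq2^{-|P_0|}\,\Xi(0)\exp\big(\tfrac12h\,\EE_{P_0}[W]\big).
\end{equation}

No interior cell is grounded, and a single interior cell forms an admissible set. By Propositions~\ref{prop:returns} and \ref{prop:bad}, each interior cell is therefore good with probability at least $1-q$. If $(z,j)$ is good, then by (G1) the closed loops occupy length at most $J\tau$ in $Q_z\times[j\tau,(j+1)\tau]$, out of a total of $r^d\tau$.

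Let $\ell\to\infty$, with $\beta$ fixed in Case A and $\beta=\ell\sqrt r$ in Case B. The proportion of non-interior cells tends to $0$, and $|P_0|=o(\beta L^d)$. So \eqref{eq:jensen} yields, for all $h>0$,
\begin{equation}\label{eq:pressure}
p(\beta,h)-p(\beta,0)\geq\tfrac12h\big(1-q-Jr^{-d}\big),
\end{equation}
with $\beta=\infty$ in Case B. In Case A the inequality extends to $\beta=\infty$ by taking the limit.

It remains to choose $r$. Take the largest integer with $r^{J+d+1}\leq\min\{(1-\nu)^{-1},\beta\}$, or let $r\to\infty$ if this minimum is infinite. In Case A with $\beta<\infty$, put $M=\lfloor\beta/\sqrt r\rfloor$. If $r$ is large then \eqref{eq:assume} holds, and \eqref{eq:pressure} gives $m^*\geq\frac12-Cr^{-d}$. This is the claimed bound with $c=d/(J+d+1)$. If $r$ is below the required threshold, the claim follows from $m^*\geq0$ after increasing $C$.\qed

\begin{proof}[Proof of Corollary~\ref{cor:loops}]
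On the torus, translation invariance gives
\[
\frac1{\beta L^d}\frac{d}{dh}\log\Xi(h)=\tfrac12\,\EE^h_L\big[\tanh(\tfrac12h|\gamma_0|)\big].
\]
By convexity the left side has $\liminf$ at least $m^*$. Since $\tanh\frac12<\frac12$, Markov's inequality gives $\limsup_L\PP^h_L(|\gamma_0|<1/h)\leq2(1-2m^*)$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:free}}\label{app:free}

We drop $z$ from the notation and take the layer to be $[0,\tau]$. Let $b=\lceil(\log r)^{3/4}\rceil$. Consider the following two events:
\begin{itemize}[leftmargin=*]
\item at each integer time, each cube of side $b$ in $Q^3$ contains more than $J$ lines with each label $\xi$;
\item there is no chain of length $k$.
\end{itemize}
The labels are independent of the motion, and $b^d\geq(\log r)^{3/2}$. So the first event fails with probability smaller than any power of $r$. The same is true of the second, as in \eqref{eq:quiet}. On the first event, (G2) holds for every relabelling.

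A relabelling is specified by at most $J$ points and their new labels, and there are at most $(Cr^d)^J$ such choices. Fix one, and fix a direction, say $\up$. It suffices to show that the probability that both events hold but (G3) fails is smaller than any power of $r$. We consider only lines whose new label is $\up$. At any time they are divided into \emph{classes} by the meetings in $Q^2$ that have occurred so far.

Suppose that at an integer time two lines are within distance $b$ of each other, in a box $B\subseteq Q^2$. Given the past, they meet in $B$ during the next unit of time with probability at least
\[
p=\exp(-Cb\log b)=r^{-o(1)}.
\]
To see this, join them by a shortest path, of length $m\leq db$. Require that its $i$th edge carries exactly one switch, which is on and falls in the $i$th of $m$ equal subintervals. Require also that no other switch touches the path. The first line then moves along the path, while the second stays in place until they meet.

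Divide time into $R=\lceil\log_2|Q^3|\rceil$ rounds of $s=\lfloor\tau/R\rfloor$ unit steps each. Let $B_i$ be $Q^1$ enlarged by $2(R-i)k$ in every direction, and let $B_i'$ be $B_i$ enlarged by $k$. For large $r$ all these boxes lie in $Q^2$.

Fix a round $i\in\{1,\dots,R\}$ and a class $\cK$ present at its start. A \emph{close pair} consists of a line in $\cK$ and a line outside $\cK$, both in $B'_i$ and within distance $b$. Consider the event that a close pair exists at each of the $s$ steps, and yet no line of $\cK$ meets a line outside $\cK$ in $B_i'$ during the round. Its probability is at most $(1-p)^s\leq\exp(-r^{1/3})$. By a union bound we may assume that it occurs for no round and no class.

Let $a_i$ be the number of classes, at the end of round $i$, which contain a line starting in $B_i$. Suppose that $a_i\geq2$, and consider one of these classes. It contains a class $\cK$ from the start of the round which has a line starting in $B_i$. Some line outside $\cK$ also starts in $B_i$. Both lines stay in $B_i'$, since there is no chain of length $k$.

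Every cube of side $b$ in $B'_i$ contains a line at each integer time. Sliding such a cube from one of our two lines to the other therefore produces a close pair. So during the round $\cK$ meets, in $B'_i$, a line of another class, and that line starts in $B_{i-1}$.

Thus each class counted by $a_i$ contains at least two classes counted by $a_{i-1}$. This shows that $a_i\leq\max\{1,a_{i-1}/2\}$. As $a_0\leq|Q^3|$, we get $a_R\leq1$. Since $B_R=Q^1$, this is (G3).\qed

\section{Proof of Corollary~\ref{cor:clusters}}\label{app:trees}

We work in one component $\ZZ^D$. Let $L_i=20^in$, and write $B(y,t)$ for the ball of radius $t$. We define families $\cZ_i(y)$ of finite sets. The family $\cZ_0(y)$ consists of the singletons in $B(y,L_0)$. For $i\geq1$, the family $\cZ_i(y)$ consists of the unions $Z_1\cup Z_2$ where, for $a=1,2$,
\[
Z_a\in\cZ_{i-1}(y_a),\qquad y_a\in L_{i-1}\ZZ^D,\qquad\big||y_a-y|-aL_i\big|\leq L_{i-1}.
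\]

By induction, each member of $\cZ_i(y)$ has $2^i$ points and lies in $B(y,3L_i)$, and its two halves are at distance at least $12L_{i-1}$. It satisfies \eqref{eq:admissible}, because
\[
\sum_{i\geq0}\frac{2^i}{12L_i}<\frac1{10n}.
\]
There are at most $C$ choices of $(y_1,y_2)$, so $|\cZ_i(y)|\leq(Cn^D)^{2^i}$.

Any $*$-connected set which meets $B(y,L_i)$ and reaches distance $2L_i$ from $y$ contains a member of $\cZ_i(y)$. This is clear for $i=0$. For $i\geq1$, the set contains points at distance exactly $L_i$ and $2L_i$ from $y$. Choose $y_1$ and $y_2$ within distance $L_{i-1}$ of these points, and apply the induction hypothesis to each.

Bad cells are interior, so Proposition~\ref{prop:bad} gives $\PP_P(y\text{ is bad})\leq q$ and
\[
\PP_P(y\text{ lies in a cluster of diameter at least }4L_i)\leq(Cn^Dq)^{2^i}.
\]
Recall that $D\leq d+1$ and $q=n^{-4(d+1)}$. Therefore
\[
\EE_P[w(y)]\leq1+(Cn)^{2D}q+\sum_{i\geq0}(CL_{i+1})^{2D}(Cn^Dq)^{2^i}\leq C.
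\]

Finally, if $y$ is enclosed, then for some $t\geq0$ the cell $y+(t,0,\dots,0)$ lies in a cluster of diameter at least $t$. The probability of this is at most
\[
4nq+\sum_{i\geq0}4L_{i+1}(Cn^Dq)^{2^i}\leq Cn^{D+1}q\leq Cn^{-3d-2}.\qquad\qed
\]

\end{document}
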